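# Nonanalytic periodic solutions of analytic state-dependent delay equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Periodic solutions of analytic differential equations with constant delay are analytic. We show that this fails for the simplest scalar equations with state-dependent delay, and that analyticity is governed by the circle map $\eta(t)=t-r(x(t))$. For equations that can be solved rationally for the delayed term, analyticity of a periodic solution forces $\eta$ to be analytically conjugate to a rotation. In the other direction, for every analytic system with one delay, a periodic solution is analytic if $\eta$ is a diffeomorphism with Diophantine rotation number. For $\dot x=\mu-x(t-x(t))$, no small orbit on the first Hopf branch is analytic, and the Poincaré–Lindstedt series diverges. For $\varepsilon\dot x=-x-kx(t-1-x(t))$, the Hopf orbits are analytic for a nowhere dense set of amplitudes of positive measure, and uncountably many of them are analytic at no point.

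## 1. Introduction

Consider
$$\dot x(t)=f\bigl(x(t),\,x(t-r(x(t)))\bigr),\qquad x(t)\in\mathbb R^n,\tag{1}$$
with $f$ and $r$ real analytic. Periodic solutions are always assumed nonconstant. Differentiating (1) shows that they are $C^\infty$. Are they analytic?

### Previous results

Nussbaum [14] proved in 1973 that the answer is yes for constant delays. Krisztin [8] proved the same for threshold delays, which become constant after a change of time [12].

Mallet-Paret and Nussbaum [12, 13] studied equations whose delayed argument is a *prescribed analytic* function $\eta(t)$. They found linear equations with nonanalytic periodic solutions. They also proved analyticity when $\eta$ is a circle diffeomorphism with rotation number in Yoccoz's class, which contains the Diophantine numbers. They name (1) as their motivation but do not treat it. Their examples can be made autonomous by appending an oscillator, but the delay remains a known analytic function of time. In (1), the delay is in general only as regular as the unknown solution.

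He and de la Llave [4] constructed analytic quasi-periodic solutions of forced state-dependent equations, for parameter sets of positive measure. Hu [6] formulated the conjecture that Nussbaum's theorem extends to (1), and announced a proof under a hypothesis that keeps $\frac{d}{dt}(t-r(x(t)))$ between two positive constants. In our counterexamples this derivative is arbitrarily close to $1$, so such bounds cannot suffice.

In the smooth category, Sieber [15] reduced the periodic problem to finitely many $C^k$ equations and deduced a $C^k$ Hopf theorem for every $k$. See [1] for a recent account of the subject. To my knowledge, no scalar equation (1) was known to have a nonanalytic periodic solution, and the question was undecided for both model equations below.

### Results

Let $x$ be a solution with minimal period $T$. Its **delay map** $\eta(t)=t-r(x(t))$ satisfies $\eta(t+T)=\eta(t)+T$. Write $\eta^m$ for its iterates. If $\eta'>0$, the **rotation number** is
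$$\rho=\lim_{m\to\infty}\frac{t-\eta^m(t)}{mT}.$$
It is *Diophantine* if $|\rho-p/q|\ge cq^{-\kappa}$ for some $c,\kappa>0$ and all fractions $p/q$. We call $\eta$ **linearizable** if $h^{-1}\circ\eta\circ h$ is a translation for some analytic diffeomorphism $h$ of $\mathbb R$ with $h(t+T)=h(t)+T$.

**Theorem A (rigidity).** *Let $x:\mathbb R\to\mathbb R^n$ be nonconstant, analytic and $T$-periodic. Let $\eta:\mathbb R\to\mathbb R$ be analytic with $\eta(t+T)=\eta(t)+T$. Suppose that $t-\eta(t)$ and the components of $x(\eta(t))$ are rational functions of $x(t)$ and finitely many of its derivatives, with denominators not identically zero in $t$. Then $\eta$ is linearizable.*

The theorem applies to all systems
$$\dot x=A(x)+B(x)\,x(t-r(x))$$
with $A,B,r$ rational and $\det B(x(t))\not\equiv0$. It also applies to scalar equations of higher order, such as van der Pol or Duffing oscillators with linear delayed feedback and rational $r$. For all of these, a periodic solution is **not analytic** if $\eta'$ vanishes somewhere, or if $\eta$ has a hyperbolic periodic orbit modulo $T$. Some condition on the delayed term is necessary, since $f$ could be independent of it.

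**Theorem B (Diophantine regularity).** *Let $f$ and $r$ be arbitrary analytic maps. Every periodic solution of (1) with $\eta'>0$ and Diophantine rotation number is analytic.*

No smallness, hyperbolicity or nondegeneracy is assumed.

Our first model is the prototype equation of [15],
$$\dot x(t)=\mu-x(t-x(t)).\tag{2}$$

**Theorem C.** *All sufficiently small periodic solutions on the Hopf branch of (2) at $x=\mu=\pi/2$ have rotation number $1/4$, and none of them is analytic. The Poincaré–Lindstedt series of the branch has radius of convergence zero.*

Here the Poincaré–Lindstedt series is the Taylor series, in the amplitude, of the triple consisting of the $2\pi$-periodic profile (with the supremum norm), the frequency and $\mu$. Thus the Hopf theorem of [15] has no analytic version.

Our second model is the Mallet-Paret–Nussbaum equation [10, 11],
$$\varepsilon\dot x(t)=-x(t)-k\,x(t-1-x(t)).\tag{3}$$
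For $k>1$ it has a Hopf bifurcation with frequency $\omega_0=\arccos(-1/k)$ at $\varepsilon_0=\sqrt{k^2-1}/\omega_0$. Let $x_\beta$, $0<\beta\le\beta_0$, be the bifurcating solutions, parametrized by amplitude.

**Theorem D.** *Let $\varepsilon>0$ and $k\ne0$. Every periodic solution $x$ of (3) has $\eta'>0$, and:*

- (a) *if $\rho$ is rational, $x$ is not analytic;*
- (b) *if $\rho$ is Diophantine, $x$ is analytic;*
- (c) *if $\rho$ is irrational, $x$ is analytic either everywhere or nowhere.*

*Moreover, for every $k>1$ and every sufficiently small $\beta_0$:*

- (d) *$x_\beta$ is nonanalytic for an open dense set of $\beta\in(0,\beta_0)$;*
- (e) *$x_\beta$ is analytic for a set of $\beta\in(0,\beta_0)$ of positive Lebesgue measure;*
- (f) *the rotation numbers of the $x_\beta$ fill an interval, and for a residual subset of this interval $x_\beta$ is analytic at no point.*

We do not decide individual Liouville rotation numbers. Theorem A also does not cover general nonlinear dependence on the delayed term.

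## 2. Proof of Theorem A

We extend $\eta$ to a holomorphic self-map of the Riemann surface of $x$, and then apply uniformization.

### Step 1: the Riemann surface

Let $Y=\widehat{\mathbb C}^{\,n+1}$. A *branch* is an irreducible germ of a complex analytic curve at a point of $Y$. We use the local parametrization theorem [2, §6]: each branch is the image of an injective holomorphic germ $\gamma:(\mathbb C,0)\to Y$. Moreover, the image of any nonconstant holomorphic germ $(\mathbb C,0)\to Y$ is a branch, and the germ factors holomorphically through the corresponding $\gamma$.

The maps sending $z$ to the image of the germ of $\gamma$ at $z$ are therefore local parametrizations of the set $\mathcal B$ of all branches. They make $\mathcal B$ a disconnected Riemann surface. It is Hausdorff because distinct branches at a point meet only at that point. This is Weyl's "analytic configuration" [16], which includes poles and algebraic branch points.

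The base-point map $\iota:\mathcal B\to Y$ is holomorphic, and the factorization property gives:

> Every nonconstant holomorphic map $G$ from a connected Riemann surface to $Y$ equals $\iota\circ\widehat G$ for a unique holomorphic map $\widehat G$ into $\mathcal B$.

Extend $x$ holomorphically to a strip $U\supset\mathbb R$, and put $\Gamma(t)=(t,x(t))$. Let $S_0$ be the component of $\mathcal B$ containing $\widehat\Gamma(U)$, and let $\pi:S\to S_0$ be its universal cover. Lift $\widehat\Gamma$ to $j:U\to S$. The components $F_0,\dots,F_n$ of $F=\iota\circ\pi$ are meromorphic on $S$, and $F\circ j=\Gamma$. In particular, $j$ is an injective immersion.

### Step 2: two commuting maps

Let $\zeta$ be a nonconstant holomorphic map from a thinner strip into $U$. Suppose $G:S\to Y$ is holomorphic and $G\circ j=\Gamma\circ\zeta$. By uniqueness, $\widehat G\circ j=\widehat\Gamma\circ\zeta$, so $\widehat G$ takes values in $S_0$. Since $S$ is simply connected, $\widehat G$ lifts to a holomorphic map $Z:S\to S$ with
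$$Z\circ j=j\circ\zeta,\qquad F\circ Z=G.$$

First take $\zeta(t)=t\pm T$ and $G=(F_0\pm T,F_1,\dots,F_n)$. By the identity theorem the two resulting maps are mutually inverse. We obtain an automorphism $\sigma$ of $S$ with
$$\sigma(j(t))=j(t+T),\qquad F_0\circ\sigma=F_0+T,\qquad F_i\circ\sigma=F_i\quad(i\ge1).$$

Next take $\zeta=\eta$. By hypothesis, $\Gamma\circ\eta$ is rational in $t$ and the $x_i^{(l)}$. Substituting $F_0$ for $t$ and $(d/dF_0)^lF_i$ for $x_i^{(l)}$ defines a suitable $G$. We obtain a holomorphic map $\Phi:S\to S$ with $\Phi\circ j=j\circ\eta$, such that
$$\text{each }F_i\circ\Phi\text{ is rational in }F_0,\dots,F_n\text{ and their derivatives with respect to }F_0.\tag{4}$$
The identity theorem gives $\Phi\circ\sigma=\sigma\circ\Phi$.

### Step 3: an invariant metric suffices

Suppose $S$ has a real-analytic conformal metric that is preserved by $\sigma$ and not expanded by $\Phi$. Pull it back by $j$ to a metric $m(t)|dt|$ on $\mathbb R$. Then $m$ is positive, analytic and $T$-periodic, and
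$$m(\eta(t))\,|\eta'(t)|\le m(t),\qquad \int_0^Tm(\eta(t))\,\eta'(t)\,dt=\int_0^Tm(t)\,dt.$$
Hence $m(\eta)\eta'=m$. A normalized primitive of $m$ conjugates $\eta$ to a translation.

By uniformization, $S$ is the sphere, the disc or the plane. Some $F_i$ with $i\ge1$ is nonconstant, and it takes the same value at the infinitely many points $j(lT)$, $l\in\mathbb Z$. This excludes the sphere. If $S$ is the disc, the hyperbolic metric has the required properties by the Schwarz–Pick lemma.

### Step 4: the plane

Let $S=\mathbb C$, so that $\sigma(z)=az+b$. This map has infinite order. If $a\neq1$, the Laurent series of a nonconstant $\sigma$-invariant $F_i$ at the fixed point shows that $a$ is a root of unity, a contradiction. We may therefore assume $\sigma(z)=z+1$.

Then $\Phi(z)-z$ is entire and $1$-periodic. If it is constant, Step 3 applies to the Euclidean metric. Assume it is not constant.

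**Claim.** *For every positive integer $K$ and all sufficiently large $R$, each $w$ with $|w|\le R$ has at least $K$ preimages under $\Phi$ in $|z|<R$.*

Suppose this fails for $R_m\to\infty$ and $|w_m|\le R_m$. Put
$$l_m=\lfloor R_m/2\rfloor,\qquad g_m(\xi)=\frac{\Phi(R_m\xi)-w_m}{l_m}.$$
Since $\Phi(z-l_m)=\Phi(z)-l_m$, the function $g_m$ takes each of the values $0$ and $1$ at fewer than $K$ points of $|\xi|<1/2$. Fix $2K$ disjoint annuli centered at $0$ in this disc. On one of them, infinitely many $g_m$ omit both values, and so form a normal family by Montel's theorem.

The $g_m$ are uniformly bounded at the real points of this annulus, because $\Phi(z)-z$ is bounded on $\mathbb R$. A subsequence is therefore uniformly bounded on a circle $|\xi|=s$. Thus $\max_{|z|=sR_m}|\Phi|=O(R_m)$ along this subsequence, and $\Phi$ is affine. Then $\Phi(z)-z$ is constant, contrary to assumption. This proves the claim.

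For a meromorphic function $g$, let $A(R,g)$ be the normalized spherical area of the image of $|z|<R$, counted with multiplicity. Let $\mathcal T(R,g)=\int_0^RA(s,g)\,ds/s$ be the Ahlfors–Shimizu characteristic. By the claim and change of variables, $A(R,F_i\circ\Phi)\ge K\,A(R,F_i)$ for large $R$. Since $K$ is arbitrary and $\mathcal T(R,F_0)\ge c\log R$ for large $R$,
$$\frac{\sum_i\mathcal T(R,F_i\circ\Phi)}{\sum_i\mathcal T(R,F_i)}\longrightarrow\infty.\tag{5}$$

We now use two standard facts of Nevanlinna theory [3, Chapters 1–3]. The characteristic of a sum, product or quotient is at most the sum of the characteristics plus $O(1)$. Also, $\mathcal T(R,g')=O(\mathcal T(R,g)+\log R)$ outside a set of $R$ of finite measure. Since $d/dF_0=(1/F_0')\,d/dz$, property (4) shows that the ratio in (5) is bounded outside such a set. This contradiction proves Theorem A. ∎

## 3. Proof of Theorem B

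Rescale time so that $T=2\pi$, and put $\alpha=-2\pi\rho$. The Herman–Yoccoz theorem [17] states that an orientation-preserving $C^\infty$ circle diffeomorphism with Diophantine rotation number is $C^\infty$ conjugate to a rotation. Thus
$$\eta\circ h=h(\cdot+\alpha)$$
for a smooth diffeomorphism $h$ with $h-\mathrm{id}$ periodic.

We construct an analytic function close to $x$, and then show that it equals $x$. The construction alternates Sieber's contraction on high Fourier modes [15] with the Newton step of KAM theory. Small divisors enter only in maintaining a complex domain that is almost invariant under the delay map. They do not affect the contraction rate.

### Notation

Let $\Sigma_\sigma=\{|\operatorname{Im}\theta|<\sigma\}$, with supremum norm $\|\cdot\|_\sigma$. All functions below are real on $\mathbb R$. By Fourier series and the Diophantine condition, there is $\ell\ge1$ with the following property. If $g$ is periodic and holomorphic on $\Sigma_\sigma$ and has mean zero, there is a periodic $w$ with
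$$w(\cdot+\alpha)-w=g,\qquad\|w\|_{\sigma-\delta}\le C\delta^{-\ell}\|g\|_\sigma\quad(0<\delta<\sigma\le1).\tag{6}$$

Let $P_N$ be Fourier truncation to the modes $|l|\le N$, and put
$$K_Ng=\sum_{|l|>N}\frac{\hat g_l}{il}e^{ilt}.$$
Then $(K_Ng)'=g-P_Ng$. Cauchy–Schwarz gives $\|K_Ng\|_{\mathbb R}\le\sqrt{2/N}\,\|g\|_{\mathbb R}$ in the supremum norm on $\mathbb R$. For periodic $u$ and real $\nu$, define
$$\eta_{u,\nu}=\mathrm{id}-r(u)+\nu,\qquad\mathcal M(u,\nu)=P_Nx+K_Nf(u,u\circ\eta_{u,\nu}).$$
Equation (1) gives $x=\mathcal M(x,0)$.

Constants $c,C>0$ depend only on $f,r,x,h$. We first fix $N$ large and then take $s>0$ small. Set
$$p=2\ell+2,\qquad\delta_m=2^{-m}s/12,\qquad\epsilon_m=\delta_m^p,\qquad s_0=s,\qquad s_{m+1}=s_m-3\delta_m.$$
Then $s_m>s/2$ for all $m$.

### The induction hypotheses

We construct real numbers $\nu_m$, holomorphic maps $h_m$ on $\Sigma_{s_m}$ with $h_m-\mathrm{id}$ periodic, and periodic holomorphic functions $u_m$ on $\Omega_m^0$, where
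$$\Omega_m^i=h_m(\Sigma_{s_m-i\delta_m}).$$
Writing $\eta_m=\eta_{u_m,\nu_m}$, we require the following.

1. The quantities $|\nu_m|$, $|h_m^{(l)}(\theta)-h^{(l)}(\operatorname{Re}\theta)|$ for $l\le1$, and $|u_m^{(l)}(t)-x^{(l)}(\operatorname{Re}t)|$ for $l\le2$ are at most $(2-2^{-m})\sqrt s$ on their domains.
2. The function $e_m=\eta_m\circ h_m-h_m(\cdot+\alpha)$ satisfies $\|e_m\|_{s_m}\le\epsilon_m$.
3. The function $E_m=\mathcal M(u_m,\nu_m)-u_m$ satisfies $|E_m|\le\epsilon_m$ on $\Omega_m^1$.

We first record consequences of conditions 1 and 2, which also show that condition 3 makes sense.

Condition 1 gives $\operatorname{Re}h_m'\ge c$ and $|h_m'|\le C$. Hence $|h_m(\theta)-h_m(\theta')|\ge c|\theta-\theta'|$, so $h_m$ is univalent. By Rouché's theorem,
$$\Omega_m^{i-1}\text{ contains the }c\delta_m\text{-neighborhood of }\Omega_m^i,\qquad\Omega_m^0\supset\Sigma_{cs/2}.\tag{7}$$
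Condition 2 now gives $\eta_m(\Omega_m^1)\subset\Omega_m^0$.

For $t\in\Omega_m^1$, the point $(u_m(t),u_m(\eta_m(t)))$ is within $C\sqrt s$ of $(x,x\circ\eta)(\operatorname{Re}t)$. Thus $f$ and $r$ are evaluated only in balls on which they are holomorphic, with uniform bounds on their derivatives.

If $g$ is periodic and holomorphic on the simply connected domain $\Omega_m^1$, so is $K_Ng$. Every point of this domain is joined to $\mathbb R$ within it by a path of length at most $Cs$. Integrating $g-P_Ng$ along this path gives, for $s$ small in terms of $N$,
$$\sup_{\Omega_m^1}|K_Ng|\le2N^{-1/2}\sup_{\Omega_m^1}|g|.\tag{8}$$

### The initial step

Let $u_0$ and $h_0-\mathrm{id}$ be the Fourier truncations of $x$ and $h-\mathrm{id}$ at frequency $1/s$, and let $\nu_0=0$. The Fourier coefficients of $x$ and $h-\mathrm{id}$ decay faster than any power. Therefore, for each fixed $A$, every derivative of the truncations is bounded on $\Sigma_{As}$, uniformly in $s$. On $\mathbb R$, every derivative of the truncation errors is $O(s^L)$ for all $L$. This gives condition 1.

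It also follows that every derivative of $e_0$ and of
$$g_0=f(u_0,u_0\circ\eta_0)-u_0'$$
is uniformly bounded on $\Sigma_{As}$ and is $O(s^L)$ on $\mathbb R$. Taylor's formula in the imaginary direction shows that $e_0$ and $g_0$ are $O(s^L)$ on $\Sigma_{As}$, for all $L$. When $1/s\ge N$ we have $E_0=K_Ng_0$. So conditions 2 and 3 hold for small $s$.

### The inductive step

Write $\delta=\delta_m$ and $\epsilon=\epsilon_m$. Put $u_{m+1}=u_m+E_m$ on $\Omega_m^1$. By (7) and Cauchy's estimates, the first two derivatives of $E_m$ are at most $C\epsilon\delta^{-2}$ on $\Omega_m^2$. Let
$$\tilde\eta=\eta_{u_{m+1},\nu_m},\qquad\tilde e=\tilde\eta\circ h_m-h_m(\cdot+\alpha).$$
Then $\|\tilde e\|_{s_m-\delta}\le C\epsilon$.

Choose the real number $\tilde\nu$ for which $g=(\tilde e+\tilde\nu)/h_m'(\cdot+\alpha)$ has mean zero. Since $h_m'>0$ on $\mathbb R$, we have $|\tilde\nu|\le C\epsilon$. Let $w$ solve (6) for this $g$, so that $\|w\|_{s_m-2\delta}\le C\epsilon\delta^{-\ell}$. Define
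$$h_{m+1}=h_m+h_m'w,\qquad\nu_{m+1}=\nu_m+\tilde\nu.$$

For $\theta\in\Sigma_{s_{m+1}}$, the segment from $h_m(\theta)$ to $h_{m+1}(\theta)$ lies in $\Omega_m^2$, by (7). In particular $\Omega_{m+1}^0\subset\Omega_m^2$. All increments in condition 1 are at most
$$C\epsilon\delta^{-\ell-1}\le C\delta^2\le2^{-m-1}\sqrt s,$$
so condition 1 persists.

We have $(\tilde\eta'\circ h_m)h_m'=h_m'(\cdot+\alpha)+\tilde e'$. Taylor's formula and the equation for $w$ therefore give $e_{m+1}=\tilde e'w+O(|w|^2)$. Thus
$$\|e_{m+1}\|_{s_{m+1}}\le C\epsilon^2\delta^{-2\ell}=C\delta^2\epsilon\le\epsilon_{m+1},$$
which is condition 2.

For $t\in\Omega_{m+1}^1$ we now have $\eta_{m+1}(t)\in\Omega_m^2$ and $|\eta_{m+1}(t)-\eta_m(t)|\le C\epsilon$. The segment between these two points lies in $\Omega_m^1$, so
$$|u_{m+1}(\eta_{m+1}(t))-u_m(\eta_m(t))|\le C\epsilon.$$
Since
$$E_{m+1}=K_N\bigl[f(u_{m+1},u_{m+1}\circ\eta_{m+1})-f(u_m,u_m\circ\eta_m)\bigr],$$
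estimate (8) gives $|E_{m+1}|\le CN^{-1/2}\epsilon$ on $\Omega_{m+1}^1$. The constant does not depend on $N$. We fix $N$ so that $CN^{-1/2}\le2^{-p}$, which proves condition 3.

### Identifying the limit

By (7), the $u_m$ converge uniformly on $\Sigma_{cs/2}$ to a holomorphic function $u$. Also $\nu_m\to\nu$, and the $h_m$ converge on $\mathbb R$ to a diffeomorphism. In the limit, $u=\mathcal M(u,\nu)$, and $\eta_{u,\nu}$ is conjugate to translation by $\alpha$.

The graphs of $\eta_{u,\nu}$ and $\eta$ must meet. Otherwise $h^{-1}(\eta_{u,\nu}(h(\theta)))-\theta-\alpha$ would have one sign and be bounded away from zero, and the two rotation numbers would differ. Evaluating at a meeting point gives $|\nu|\le C\|u-x\|_{\mathbb R}$. Hence
$$\|u-x\|_{\mathbb R}=\|\mathcal M(u,\nu)-\mathcal M(x,0)\|_{\mathbb R}\le CN^{-1/2}\|u-x\|_{\mathbb R}.$$
If $N$ was chosen large enough, then $x=u$. ∎

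## 4. Proof of Theorem D(a)–(c)

Let $\omega=2\pi/T$. For (3), put $y(s)=\omega x(s/\omega)$. For (2), put $y(s)=\omega(x(s/\omega)-\mu)$. In both cases $y$ is $2\pi$-periodic and
$$y'=-ay-b\,y\circ\eta,\qquad\eta(s)=s-\tau-y(s),\tag{9}$$
where $\eta$ now denotes the rescaled delay map. The coefficients are
$$(a,b,\tau)=\Bigl(\frac1{\varepsilon\omega},\frac{k}{\varepsilon\omega},\omega\Bigr)\ \text{ for (3)},\qquad(a,b,\tau)=\Bigl(0,\frac1\omega,\omega\mu\Bigr)\ \text{ for (2)}.$$

Define
$$y_j=y\circ\eta^j,\qquad\lambda_j=\eta'\circ\eta^j,\qquad u_j=(\eta^j)'=\lambda_0\cdots\lambda_{j-1},\qquad u_0=1.$$
Then $y_j=\eta^j-\eta^{j+1}-\tau$ and $\lambda_j=1+ay_j+by_{j+1}$. Differentiating gives
$$y_j'=u_j-u_{j+1},\qquad\lambda_j'=au_j+(b-a)u_{j+1}-bu_{j+2}.\tag{10}$$

For the rest of this section, assume $ab\ne0$. At any zero of $\lambda_0$, (10) gives $\lambda_0'=a$. A periodic function cannot cross zero always in the same direction, so $\lambda_0$ has no zeros. Its mean is $1$, hence $\eta'>0$ (compare [10]).

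**Proposition.** *If $ab\neq0$ and $y$ is a nonconstant $2\pi$-periodic solution of (9), no iterate $\eta^q$ with $q\ge1$ is a translation by a multiple of $2\pi$.*

*Proof.* Suppose that $\eta^q$ is such a translation. Then $u_j$ and $\lambda_j$ are $q$-periodic in $j$. By (10), the functions $\lambda_0,\dots,\lambda_{q-1}$ solve a polynomial ordinary differential equation, so they are analytic. The ring $R=\mathbb C[\lambda_0^{\pm1},\dots,\lambda_{q-1}^{\pm1}]$ is therefore a domain. Its fraction field $L$ is closed under differentiation. Put
$$G_j=\frac{\lambda_j'}{u_j\lambda_j}=\frac a{\lambda_j}+b-a-b\lambda_{j+1}.\tag{11}$$
The function $G_0=(\log\eta')'$ is not constant, since otherwise periodicity would make $y$ constant. We construct a valuation at which $G_0$ has a pole, and show that this contradicts (10).

*Step 1: a valuation.* There are algebraically independent Laurent monomials $z_1,\dots,z_d$ in the $\lambda_j$ such that $R$ is integral over $R_0=\mathbb C[z_1^{\pm1},\dots,z_d^{\pm1}]$. This is Noether normalization for Laurent polynomials. Indeed, if generators $\xi_1,\dots,\xi_m$ satisfy a relation, substitute $\xi_i=\tilde\xi_i\xi_m^{Q^i}$ for $i<m$, with $Q$ large. The monomials in the relation then have distinct degrees in $\xi_m$. So $\xi_m^{\pm1}$ are integral over the ring generated by the $\tilde\xi_i^{\pm1}$, and we proceed by induction.

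Since $R_0$ is integrally closed, the monic minimal polynomial of $G_0$ over $\mathbb C(z)$ has coefficients in $R_0$. They are not all constant, so some nonzero exponent occurs in one of them. Choose a translation-invariant total order on $\mathbb Q^d$ in which this exponent is negative.

Let $\mathbb H$ be the field of Hahn series $\sum_{w\in\mathbb Q^d}c_wz^w$ with complex coefficients and well-ordered support. Let $v$ be its valuation, the least exponent. The field $\mathbb H$ is algebraically closed [9]. One coefficient of the minimal polynomial has negative valuation, so one of its roots does too. Embed $L$ in $\mathbb H$ over $\mathbb C(z)$, sending $G_0$ to this root. Then
$$v(G_0)<0.\tag{12}$$

*Step 2: valuations of derivatives.* The derivations $\vartheta_i=z_i\,\partial/\partial z_i$ act termwise on $\mathbb H$. For $g\in L$,
$$g'=\sum_i\frac{z_i'}{z_i}\,\vartheta_ig,$$
because both sides are derivations that agree on $\mathbb C(z)$, and $L$ is algebraic over $\mathbb C(z)$.

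Let $\chi=\min_iv(z_i'/z_i)$, and let $c_i$ be the coefficient of $z^\chi$ in $z_i'/z_i$. Then $\psi(w)=(c_1,\dots,c_d)\cdot w$ is a nonzero additive map $\mathbb Q^d\to\mathbb C$. The series $\vartheta_ig/g$ equals the $i$th coordinate of $v(g)$ plus terms of positive valuation. Hence, for nonzero $g\in L$,
$$v(g'/g)\ge\chi,\quad\text{with equality if and only if }\psi(v(g))\ne0.\tag{13}$$

Put
$$N_j=v(u_j)-\chi,\qquad w_j=v(\lambda_j)=N_{j+1}-N_j.$$
The $w_j$ span $\mathbb Q^d$, so $\psi(w_j)\ne0$ for some $j$.

*Step 3: the case $\min_jN_j\le0$.* Call $j$ *minimal* if $N_j$ attains the minimum. For minimal $j$, (13) gives $v(G_j)\ge-N_j\ge0$.

If $j$ is minimal and $j+1$ is not, then $v(a/\lambda_j)=-w_j<0$. This pole must cancel in (11), so $w_{j+1}=-w_j$, and $j+2$ is minimal. By periodicity, no two consecutive indices are nonminimal.

By (12), the index $0$ is not minimal, so $1$ is. Then $w_0<0\le w_1$, and (11) gives $v(G_0)\ge0$. This contradicts (12).

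*Step 4: the case that all $N_j>0$.* Now (10) gives $v(\lambda_j')>\chi$ for all $j$. By (13),
$$\psi(w_j)\ne0\quad\Longrightarrow\quad w_j=v(\lambda_j')-\chi>0.\tag{14}$$
Take $j$ with $\psi(w_j)\ne0$, so that $N_{j+1}>N_j$.

- If $N_{j+2}>N_j$, then $au_j$ is the unique term of least valuation in (10). Hence $w_j=N_j$, and $\psi(N_{j+1})=2\psi(N_j)\ne0$.
- If $N_{j+2}\le N_j$, then $w_{j+1}<0$, so $\psi(w_{j+1})=0$ by (14). The equality $N_{j+2}=N_j$ would give $w_{j+1}=-w_j$, which is therefore impossible. Thus $bu_{j+2}$ is the unique term of least valuation, and $w_j=N_{j+2}$. This says $N_j=-w_{j+1}$, so $\psi(N_j)=0\ne\psi(N_{j+1})$.

In both cases $|\psi(N_{j+1})|>|\psi(N_j)|$. When $\psi(w_j)=0$, the two quantities are equal. So $|\psi(N_j)|$ is nondecreasing in $j$ and increases at least once. This contradicts its periodicity. ∎

**Proof of D(a).** If $x$ is analytic, Theorem A shows that $\eta$ is linearizable. If also $\rho=p/q$, then $\eta^q=\mathrm{id}-2\pi p$, contradicting the Proposition.

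**Proof of D(b).** This is Theorem B.

**Proof of D(c).** We argue as in [12, Corollary 3.6]. The set of points where $y$ is analytic is open and periodic. It is forward invariant under $\eta$, because $y\circ\eta=-(y'+ay)/b$ and $\eta$ is a local analytic diffeomorphism at each such point. If $\rho$ is irrational, every backward orbit is dense in the circle by Denjoy's theorem. The set is therefore empty or all of $\mathbb R$. ∎

## 5. The Hopf branches

The characteristic functions of (2) and (3) are $\zeta+e^{-\mu\zeta}$ and $\varepsilon\zeta+1+ke^{-\zeta}$. At the stated parameter values, their only imaginary roots are $\pm i$ and $\pm i\omega_0$, respectively. These roots are simple and cross the axis transversally.

Sieber's Hopf theorem [15, §§3 and 6] therefore gives a branch of periodic solutions, locally unique up to time shift. Its profile, frequency and parameter are $C^l$ functions of the amplitude $\beta$ near $0$, for every $l$. Differentiating (9) gives joint $C^l$ regularity in $(\beta,s)$. In particular, the remainders below may be differentiated in $s$. We normalize phase and amplitude so that
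$$y(s)=2\beta\cos s+O(\beta^2).\tag{15}$$

The coefficient $y^{[m]}$ of $\beta^m$ in the Taylor series of $y$ is a trigonometric polynomial of degree at most $m$. To see this by induction, expand (9). The linearized operator applied to $y^{[m]}$ equals a linear combination of products of translated derivatives of earlier coefficients, of total order at most $m$. This operator is diagonal in the Fourier basis, and it annihilates only the modes $\pm1$.

### Proof of Theorem C

Here $a=0$, $b=1+O(\beta)$ and $\tau=\pi/2+O(\beta)$. For small $\beta$ we have $\eta'>0$, and (10) becomes
$$(\log\lambda_j)'=b\Bigl(u_j-\frac{u_ju_{j+2}}{u_{j+1}}\Bigr)=-b^2u_jy_{j+2}.\tag{16}$$
Put $d=\eta^4-\mathrm{id}+2\pi$, which is $O(\beta)$. We show that $d$ changes sign.

*Step 1: $d$ is not $O(\beta^5)$.* Suppose it is. Then $u_4=u_0+O(\beta^5)$, $u_5=u_1+O(\beta^5)$ and $(\log u_4)'=O(\beta^5)$. Define
$$P=\lambda_0\lambda_2-1=\frac{u_1u_3}{u_0u_2}-1,\qquad V=\frac1{u_0}-\frac1{u_1}+\frac1{u_2}-\frac1{u_3}.$$
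Summing (16) over $j=0,2$, and then over $j=0,1,2,3$, gives
$$\frac{P'}{1+P}=b\,u_0u_2V+O(\beta^5),\qquad(\log u_4)'=b(u_0u_2-u_1u_3)V+O(\beta^5).$$
Together these imply $PP'=O(\beta^5)$.

Since $y_1+y_3=O(\beta^2)$, we can write $P=\beta^2P_2+O(\beta^3)$. Then $P_2P_2'=0$, so $P_2$ is constant. On the other hand,
$$u_0u_2V=(\lambda_0-1)(\lambda_1-1)+\frac{\lambda_0P}{1+P}=b^2y_1y_2+\frac{\lambda_0P}{1+P}.$$
Comparing coefficients of $\beta^2$ gives $P_2'=P_2-4\sin s\cos s$. No constant satisfies this equation, a contradiction.

Thus $d=\beta^md_m+O(\beta^{m+1})$ for some $1\le m\le4$ and some $d_m\not\equiv0$.

*Step 2: an exact identity.* By (9), (10) and (16),
$$y_2y_0'=y_2u_0-y_2u_1=-b^{-2}(\log\lambda_0)'+b^{-1}y_1'.$$
Hence $\int_0^{2\pi}y_2y_0'\,ds=0$. Integration by parts gives $\int_0^{2\pi}y_0y_2'\,ds=0$. The substitution $s\mapsto\eta^2(s)$ gives $\int_0^{2\pi}y_4y_2'\,ds=0$. Subtracting,
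$$\int_0^{2\pi}\bigl(y(s+d(s))-y(s)\bigr)\,y_2'(s)\,ds=0.$$
By (15), the coefficient of $\beta^{m+2}$ yields
$$\int_0^{2\pi}d_m(s)\sin^2s\,ds=0.$$

So $d_m$ changes sign, and so does $d$ for all small $\beta\neq0$. The map $\eta^4+2\pi$ therefore has fixed points but is not the identity. Thus $\rho=1/4$ and $\eta$ is not linearizable. By Theorem A, $y$ is not analytic.

*Step 3: divergence.* Suppose that the Poincaré–Lindstedt series has positive radius of convergence. Then so does the Taylor series of $(y,b,\tau)$. Bernstein's inequality for trigonometric polynomials gives
$$|y^{[m]}(s)|\le e^{m|\operatorname{Im}s|}\,\|y^{[m]}\|_{\mathbb R}.$$
The sum is therefore holomorphic in $(\beta,s)$ near $\{0\}\times\mathbb R$. It solves (9), since both sides are analytic and have the same Taylor series in $\beta$. But Steps 1 and 2 apply to any smooth family of solutions with these leading terms, and show that its small nonzero members are not analytic. This contradiction completes the proof. ∎

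### Proof of Theorem D(d)–(f)

*Step 1: the rotation number varies along the branch.* Since $e^{-i\omega_0}\ne\pm1$, the conjugacy equation can be solved through order $\beta^2$. At order $m=1,2$ it has the form
$$H^{[m]}-H^{[m]}(\cdot-\omega_0)+\alpha_m=\text{a known trigonometric polynomial of degree}\le m.$$
We obtain $H=\beta H^{[1]}+\beta^2H^{[2]}$, with $H^{[m]}$ of degree at most $m$, and $\alpha=\omega_0+\alpha_1\beta+\alpha_2\beta^2$, such that $h=\mathrm{id}+H$ satisfies
$$g_\beta(\theta):=h^{-1}(\eta(h(\theta)))=\theta-\alpha+O(\beta^3).$$

Put $Y=y\circ h$, $W=Y+kY(\cdot-\alpha)$ and $\gamma=\varepsilon\omega$. Equation (9) gives
$$Y=\alpha-\omega+H-H(\cdot-\alpha)+O(\beta^3),\qquad\gamma Y'+W+H'W=O(\beta^4).\tag{17}$$
Let $z=e^{-i\omega_0}$ and $\gamma_0=\sqrt{k^2-1}$. The Hopf relation $i\gamma_0+1+kz=0$ gives
$$k=-\frac{2z}{1+z^2},\qquad\gamma_0=\frac{i(1-z^2)}{1+z^2}.$$

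We compare Fourier coefficients in (17). To leading order, $\hat W_l=(1+kz^l)\hat Y_l$ and $\hat H_l=\hat Y_l/(1-z^l)$ for $l=1,2$. Up to $O(\beta^2)$,
$$\hat Y_1=\beta,\qquad\hat H_1=\frac\beta{1-z},\qquad\hat W_1=-i\gamma_0\beta.$$
Modes $0$ and $2$ of the second equation give, up to $O(\beta^3)$,
$$\hat W_0=\gamma_0\beta^2,\qquad\hat Y_2=\frac{-\gamma_0\beta^2}{(1-z)(2i\gamma_0+1+kz^2)}=\frac{i(1+z)\beta^2}{(1-z)^2(1+2z)}.$$
Mode $1$ of $H'W$ is therefore
$$i\hat H_1\hat W_0+2i\hat H_2\hat W_{-1}-i\hat H_{-1}\hat W_2+O(\beta^4)=B\beta^3+O(\beta^4),$$
where, listing the three contributions in order,
$$B=\frac{(1+z)\bigl[(-1+3z^2-2z^3)+2-(z+z^2+2z^3)\bigr]}{(1+z^2)(1-z)^2(1+2z)}.$$
With $c=\cos\omega_0=-1/k$, this becomes
$$B=\frac{2z^{-3}+z^{-2}+2z^{-1}-3-10z-4z^2}{4c(c-1)(5+4c)}.$$
The numerator has real part $2c(4c-7)(c+1)$. Hence
$$\operatorname{Re}B=\frac{(7k+4)(k-1)}{2(k+1)(5k-4)}>0.$$

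Mode $1$ of the second equation in (17), divided by $\hat Y_1$, reads
$$i\gamma+1+ke^{-i\alpha}+B\beta^2=O(\beta^3).$$
Its real part gives $\alpha_1=0$ and $\alpha_2=\operatorname{Re}B/\gamma_0>0$.

Consequently $\partial_\beta g_\beta=-2\alpha_2\beta+O(\beta^2)<0$ on $(0,\beta_0]$, and
$$2\pi\rho(\beta)=\omega_0+\alpha_2\beta^2+O(\beta^3).$$
In a continuous, strictly monotone family of circle homeomorphisms, the rotation number is continuous and monotone, and takes each irrational value at most once [7, §11.1]. In particular, the values $\rho(\beta)$ fill a nondegenerate interval $I$.

*Step 2: proof of (d).* By Step 1, every open parameter interval contains a $\beta_*$ with rational rotation number $p/q$. At $\beta_*$, the function $g_\beta^q-\mathrm{id}+2\pi p$ has a zero. By the Proposition, it is not identically zero. It decreases strictly with $\beta$, so it changes sign for all nearby $\beta$ on at least one side of $\beta_*$. These parameters have rotation number $p/q$, and their solutions are nonanalytic by (a).

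*Step 3: proof of (e).* We use an idea of Herman [5]. Let $D$ be the Borel set of parameters with Diophantine rotation number. If $\beta_*\in D$, then $g_{\beta_*}$ is smoothly conjugate to a rotation. In the conjugating coordinate, $g_\beta$ is within $C(\beta_*)|\beta-\beta_*|$ of that rotation. Hence
$$|\rho(\beta)-\rho(\beta_*)|\le C(\beta_*)|\beta-\beta_*|.$$
Thus $D$ is a countable union of sets on each of which $\rho$ is Lipschitz. Since $\rho(D)$ has full measure in $I$, the set $D$ cannot be null. Now apply (b).

*Step 4: proof of (f).* Let $\mathcal A_m$ be the set of $\beta\in[1/m,\beta_0]$ for which the Fourier coefficients of $y$ satisfy $|\hat y_l|\le me^{-|l|/m}$ for all $l$. These sets are compact, and their union is the set of parameters with analytic solutions.

By (a), the compact set $\rho(\mathcal A_m)$ contains no rational number, so it is nowhere dense. Therefore
$$I\setminus\Bigl(\mathbb Q\cup\bigcup_m\rho(\mathcal A_m)\Bigr)$$
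is residual in $I$. A solution $x_\beta$ with rotation number in this set is not analytic, and by (c) it is analytic at no point. ∎
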